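\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\title{Arnold's transversality hypothesis\\ on hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a closed hyperbolic surface, and let $f_1,\ldots,f_m$ be a basis of an eigenspace of its
Laplacian. We prove that the products $f_a\,f_b$, $a\le b$, are linearly independent. Hence every
eigenvalue of $X$ satisfies the strong Arnold hypothesis, even within the conformal class. Combining
this with known surfaces of high multiplicity, we disprove Colin de Verdi\`{e}re's conjecture that his
graph parameter $\mu$ is maximized, among the graphs embedded in a given surface, by a complete graph.
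We also show that the strong Arnold hypothesis fails on some closed hyperbolic $4$-manifolds.
\end{abstract}

\section{Introduction}

Let $X$ be a closed connected Riemannian manifold, and let $\lambda>0$ be an eigenvalue of $-\Delta$,
with multiplicity $m$ and a basis of real eigenfunctions $f_1,\ldots,f_m$. When the metric is perturbed,
$\lambda$ splits into the spectrum of a symmetric $m\times m$ matrix depending on the perturbation.
The strong Arnold hypothesis, proposed in \cite{a} and made precise by Colin de Verdi\`{e}re in
\cite{cdv88}, asks that this dependence be a submersion. If it holds, the multiplicity can be restored
after any small change of the problem, such as a discretization.

The hypothesis can be expressed in terms of the eigenfunctions alone. Given a real symmetric
$m\times m$ matrix $A$, consider the equations
\begin{eqnarray}
\sum_{a,b}A_{ab}\,f_a\,f_b&=&0,\label{eqn:rel-0}\\
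\sum_{a,b}A_{ab}\,df_a\otimes df_b&=&0.\label{eqn:rel-1}
\end{eqnarray}

\begin{defn}
The eigenvalue $\lambda$ is \textit{stable} if the only $A$ satisfying both (\ref{eqn:rel-0}) and
(\ref{eqn:rel-1}) is $A=0$. It is \textit{conformally stable} if the only $A$ satisfying
(\ref{eqn:rel-0}) is $A=0$.
\end{defn}

By a theorem of Besson (\cite{be}; see Theorem 1.1 of \cite{gk}), a stable eigenvalue satisfies the strong
Arnold hypothesis in the space of all metrics, and a conformally stable one satisfies it in the conformal
class. Conversely, a non-zero solution of (\ref{eqn:rel-0}) and (\ref{eqn:rel-1}) annihilates the first
variation of the splitting matrix, so that the hypothesis fails.

Let us first look at some surfaces of constant curvature.

On the round $2$-sphere every eigenvalue is stable \cite{cdv88}.

On a flat $2$-torus, let $\xi_1,\ldots,\xi_4$ be pairwise non-proportional frequencies of equal length.
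The four vectors $(1,\xi_j\otimes\xi_j)$ lie in a three-dimensional space, and so satisfy a linear relation.
If we give the $j$-th coefficient of that relation to both $\cos\langle\xi_j,x\rangle$ and
$\sin\langle\xi_j,x\rangle$, we get a diagonal solution of (\ref{eqn:rel-0}) and (\ref{eqn:rel-1}).
Thus the hypothesis can fail, as was observed in \cite{cdv88}.

On the hyperbolic upper half-plane, for $0<s<1/2$ the functions $y^s$, $y^{1-s}$, $x\,y^s$, $x\,y^{1-s}$
are independent eigenfunctions with eigenvalue $s\,(1-s)$, and
$$
y^s\cdot\left(x\,y^{1-s}\right)-\left(x\,y^s\right)\cdot y^{1-s}=0.
$$
So negative curvature does not exclude (\ref{eqn:rel-0}) locally.

For general metrics, Greilhuber and Kepplinger \cite{gk} have shown that the hypothesis holds outside a set
of infinite codimension. They have also shown that an eigenvalue is stable if $m\le 6$, and conformally
stable if $m\le 3$. These results do not apply to a given hyperbolic surface with an eigenvalue of high
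multiplicity, and as far as we know the question has remained open for such surfaces. Our first result
settles it.

Let $\mathbb{D}$ be the unit disc with the metric of curvature $-1$. A group of isometries of $\mathbb{D}$
is non-elementary if it has no finite orbit in $\overline{\mathbb{D}}$.

\begin{thm}
\label{thm:surface}
Let $\Gamma$ be a non-elementary group of isometries of $\mathbb{D}$, and let $\lambda>0$. Suppose that
$f_1,\ldots,f_m$ are linearly independent, real, $\Gamma$-invariant solutions of $\Delta f=-\lambda f$.
Then the products $f_a\,f_b$, $1\le a\le b\le m$, are linearly independent.
\end{thm}

No growth or integrability condition is imposed, so the statement also covers orbifolds and Maass forms.
Cocompact groups are non-elementary. In view of Besson's theorem, we have:

\begin{cor}
\label{cor:stable}
Every positive eigenvalue of a closed hyperbolic surface is conformally stable, hence stable. If its
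multiplicity is $m$, the nearby metrics for which it does not split form a submanifold of codimension
$m(m+1)/2-1$, both in the space of all metrics and in the conformal class.
\end{cor}

The main application concerns the graph parameter introduced in \cite{cdv90} (see also \cite{hls}).

\begin{defn}
\label{defn:mu}
Let $G$ be a finite connected simple graph. Then $\mu(G)$ is the largest corank of a real symmetric matrix
$M$, indexed by the vertices of $G$, such that:
\begin{enumerate}
\item for $v\neq w$, $M_{vw}<0$ if $v$ and $w$ are adjacent, and $M_{vw}=0$ otherwise;
\item $M$ has exactly one negative eigenvalue, counted with multiplicity;
\item if $Y$ is symmetric, $MY=0$, and $Y_{vw}=0$ whenever $v$ and $w$ are equal or adjacent, then $Y=0$.
\end{enumerate}
\end{defn}

For a closed surface $S$, let $\mu(S)$ be the maximum of $\mu(G)$ over the graphs that embed in $S$.
Let $\mathfrak{m}(S)$ be the maximal multiplicity of the second eigenvalue of a Schr\"{o}dinger operator on
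$S$, and let $\mathrm{chr}(S)$ be the order of the largest complete graph that embeds in $S$. One has
\cite{cdv90}
\begin{equation}
\label{eqn:chain}
\mathrm{chr}(S)-1\le \mu(S)\le \mathfrak{m}(S).
\end{equation}
For the orientable surface $S_\mathrm{g}$ of genus $\mathrm{g}$, the Ringel--Youngs theorem \cite{ry} gives
\begin{equation}
\label{eqn:heawood}
\mathrm{chr}(S_\mathrm{g})-1=\left\lfloor \frac{5+\sqrt{1+48\,\mathrm{g}}}{2}\right\rfloor .
\end{equation}
Colin de Verdi\`{e}re conjectured that both inequalities in (\ref{eqn:chain}) are equalities
(\cite{cdv86}, \cite{cdv90}; see \cite{ll} for the graph form). This is true for the sphere, the torus
and $S_2$; the last case follows from S\'{e}vennec's bound $\mathfrak{m}(S)\le 5-\chi(S)$ for
$\chi(S)<0$ \cite{se}.

The conjecture on $\mathfrak{m}(S)$ was disproved by Fortier Bourque, Gruda-Mediavilla, Petri and Pineault
\cite{fgpp}. By a computer-assisted argument, they proved the following.

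\begin{quote}
There are closed connected orientable hyperbolic surfaces of genus $10$ and $17$ whose first positive
eigenvalue has multiplicity $16$ and $21$, respectively.
\end{quote}

This does not by itself decide the weaker conjecture $\mu(S)=\mathrm{chr}(S)-1$. The third condition in
Definition \ref{defn:mu} is a discrete Arnold hypothesis, and a multiplicity produced by symmetry need not
be stable. Theorem \ref{thm:surface} supplies the missing stability.

\begin{thm}
\label{thm:graph}
Let $X$ be a closed connected orientable hyperbolic surface whose first positive eigenvalue has
multiplicity $m$. Then $X$ has a triangulation whose $1$-skeleton $G$ satisfies $\mu(G)\ge m$.
\end{thm}

\begin{cor}
\label{cor:conjecture}
We have $\mu(S_\mathrm{g})\ge 16$ for $\mathrm{g}\ge 10$, and $\mu(S_\mathrm{g})\ge 21$ for
$\mathrm{g}\ge 17$. In particular, $\mu(S_\mathrm{g})>\mathrm{chr}(S_\mathrm{g})-1$ for
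$10\le \mathrm{g}\le 15$ and for $17\le \mathrm{g}\le 28$.
\end{cor}

For instance, some graph of genus at most $10$ has $\mu\ge 16$, while the conjectured bound is $13$.

Next we ask whether Corollary \ref{cor:stable} extends to higher dimensions. It does not. Let
$\mathbf{H}^n_{\mathbb{H}}$ be the quaternionic hyperbolic space of real dimension $4n$, normalized so that its
minimal sectional curvature is $-4$. Thus $\mathbf{H}^1_{\mathbb{H}}$ is the real hyperbolic $4$-space of
curvature $-4$.

\begin{thm}
\label{thm:theta}
For any $n\ge 1$ and $r\ge 0$ there is a closed manifold $X$, locally isometric to
$\mathbf{H}^n_{\mathbb{H}}$, with the following property. The number $8n$ is an eigenvalue of $X$, and if
$(f_a)$ is a real basis of its eigenspace, then for some real symmetric $A\neq 0$ the function
$$
(z,w)\mapsto\sum_{a,b}A_{ab}\,f_a(z)\,f_b(w)
$$
vanishes on the diagonal of $X\times X$, together with all its derivatives of order at most $r$.
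\end{thm}

Taking $r=2$ yields (\ref{eqn:rel-0}) and (\ref{eqn:rel-1}). Furthermore, for $n\ge 2$ no closed quotient of
$\mathbf{H}^n_{\mathbb{H}}$ has an eigenvalue in $(0,8n)$, by Kostant's determination of the spherical
complementary series \cite{ko}. After rescaling the metric in the case $n=1$, we obtain:

\begin{cor}
There is a closed $4$-manifold of constant curvature $-1$ on which $2$ is an unstable eigenvalue. For every
$n\ge 2$ there is a closed quotient of $\mathbf{H}^n_{\mathbb{H}}$ whose first positive eigenvalue is
unstable.
\end{cor}

\begin{rem}
We do not know whether the hypothesis holds on closed hyperbolic $3$-manifolds. Also, Corollary
\ref{cor:conjecture} says nothing about the order of growth of $\mu(S_\mathrm{g})$ as
$\mathrm{g}\rightarrow+\infty$.
\end{rem}

In closing, let us describe the methods and their sources. To prove Theorem \ref{thm:surface}, we lift the
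eigenfunctions to the unit circle bundle and decompose the module they generate under the circle action.
A quadratic relation gives a matrix of rank at most $m$, indexed by pairs of weights. As the weights go to
infinity along the ray through $(1,-1)$, the rescaled matrix tends to the Hankel matrix of the Taylor
coefficients of an automorphic holomorphic differential. That differential must then be rational, which is
impossible.

The use of raising and lowering operators at large weight is due to Bryant \cite{br}. He showed in this way
that a surface of constant negative curvature has no minimal isometric immersion into a sphere. In that
problem $A$ is positive definite and the right hand side of (\ref{eqn:rel-0}) is $1$. The use of the first
non-vanishing holomorphic differential goes back to Calabi \cite{ca}. The Hankel limit is what lets us treat
an indefinite $A$ and a vanishing right hand side.

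The passage from stable multiplicities to graphs by finite elements is an idea of Colin de Verdi\`{e}re (see
\cite{cdv88}, \cite{cm}); we prove the version that we need. The eigenfunctions in Theorem \ref{thm:theta}
are theta series on an anisotropic group, in the manner of Kazhdan \cite{ka} and Borel--Wallach \cite{bw}.
The relations among them come from rational orthogonal substitutions, as do Riemann's theta relations
(Chapter II, \S 6 of \cite{mu}).

\section{Preliminaries}

\subsection{The weight components}
\label{subsect:weights}

We identify the unit circle bundle of $\mathbb{D}$ with $\mathcal{G}=\mathrm{PSU}(1,1)$. The matrices
$$
E_0=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\qquad
E_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
E_-=\begin{pmatrix}0&0\\1&0\end{pmatrix}
$$
define complex left-invariant vector fields on $\mathcal{G}$. They satisfy $[E_0,E_\pm]=\pm E_\pm$,
$[E_+,E_-]=2E_0$, and $\overline{E_+\varphi}=E_-\overline{\varphi}$. The circle acts on the right by
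$\exp(i\theta E_0)$, and $\varphi$ has \textit{weight} $l$ if $E_0\varphi=l\,\varphi$.

A function $f$ on $\mathbb{D}$ is identified with the function $h\mapsto f(h\cdot 0)$, of weight $0$. Then
\begin{equation}
\label{eqn:E-on-functions}
E_+f(h)=\partial_z(f\circ h)(0),\qquad E_-f(h)=\partial_{\overline{z}}(f\circ h)(0),\qquad E_-E_+f=\Delta f.
\end{equation}
The Casimir operator $E_-E_++E_0^2+E_0=E_+E_-+E_0^2-E_0$ commutes with all these vector fields.

Let $\lambda$ and the $f_a$ be as in Theorem \ref{thm:surface}. For $l\in\mathbb{Z}$ set
$$
\nu_l=\sqrt{\lambda+l\,(l+1)}.
$$
Then $\nu_l>0$, $\nu_{-l-1}=\nu_l$, and $\nu_l\sim l$ as $l\rightarrow+\infty$. Define
$u_l:\mathcal{G}\rightarrow\mathbb{C}^m$ by $u_0=(f_1,\ldots,f_m)$ and
$$
u_{l+1}=\nu_l^{-1}\,E_+u_l\quad (l\ge 0),\qquad u_{l-1}=-\nu_{l-1}^{-1}\,E_-u_l\quad (l\le 0).
$$

\begin{lem}
\label{lem:ladder}
For every $l\in\mathbb{Z}$, the map $u_l$ has weight $l$, and
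\begin{equation}
\label{eqn:ladder}
E_+u_l=\nu_l\,u_{l+1},\qquad E_-u_l=-\nu_{l-1}\,u_{l-1},\qquad \overline{u_l}=(-1)^l\,u_{-l}.
\end{equation}
If $e$ is the identity of $\mathcal{G}$, the vectors $u_l(e)$, $l\in\mathbb{Z}$, span $\mathbb{C}^m$.
\end{lem}

\begin{proof}
The Casimir operator acts by $-\lambda$ on $u_0$, hence on every $u_l$. Therefore
$E_-E_+u_l=-\nu_l^2\,u_l$ and $E_+E_-u_l=-\nu_{l-1}^2\,u_l$, which gives the first two relations. The third
follows by induction on $|l|$, since $u_0$ is real.

Suppose that a linear form $\xi$ kills every $u_l(e)$. By (\ref{eqn:ladder}), all derivatives of
$\xi\circ u_0$ vanish at $e$. Eigenfunctions are real-analytic, so $\xi\circ u_0=0$. Since the $f_a$ are
independent, $\xi=0$.
\end{proof}

\subsection{Holomorphic differentials}

\begin{lem}
\label{lem:differential}
Let $q\in\mathcal{C}^\infty(\mathcal{G})$ have weight $r\ge 1$, and suppose $E_-q=0$. Then
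\begin{equation}
\label{eqn:q-Q}
q(h)=Q(h\cdot 0)\,h'(0)^r
\end{equation}
for a holomorphic function $Q$ on $\mathbb{D}$, and $E_+^kq(e)=Q^{(k)}(0)$ for every $k\ge 0$. If $q\neq 0$
is left-invariant under a non-elementary subgroup $\Gamma\subseteq\mathcal{G}$, then $Q$ is not a rational
function.
\end{lem}

\begin{proof}
For $h=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ we have $h\cdot 0=b/d$ and $h'(0)=d^{-2}$.
Thus $h'(0)$ has weight $1$ and is killed by $E_-$. Hence $q(h)\,h'(0)^{-r}$ descends to a function $Q$ on
$\mathbb{D}$, and $Q$ is holomorphic by (\ref{eqn:E-on-functions}).

The right hand side of (\ref{eqn:q-Q}) extends holomorphically to a neighborhood of the identity in
$\mathrm{SL}_2(\mathbb{C})$, and its value at $\exp(tE_+)$ is $Q(t)$. This proves the formula for
$E_+^kq(e)$.

If $q$ is $\Gamma$-invariant, so is the differential $Q(z)\,dz^r$. Suppose that $Q\neq 0$ is rational. Then
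$Q(z)\,dz^r$ is a $\Gamma$-invariant meromorphic differential on $\mathbb{P}^1$. Its divisor has degree
$-2r\neq 0$, so its support is a non-empty finite $\Gamma$-invariant set. Reflection in the unit circle commutes
with $\Gamma$, and so $\Gamma$ has a finite orbit in $\overline{\mathbb{D}}$, a contradiction.
\end{proof}

\subsection{Theta series}
\label{subsect:theta}

Let $(W,\omega)$ be a rational symplectic vector space of dimension $2d$, with a fixed rational symplectic
basis. Let $\varrho$ be the Weil representation of the metaplectic group $\mathrm{Mp}(W_\mathbb{R})$ on the
Schwartz space $\mathcal{S}(\mathbb{R}^d)$. We shall use three standard facts (\cite{fo}, \cite{lv},
\cite{we}).

\begin{enumerate}
\item[(W1)] Each $\omega$-compatible complex structure $J$ on $W_\mathbb{R}$ determines a line in
$\mathcal{S}(\mathbb{R}^d)$, spanned by a Gaussian $\exp(\pi i\,x^tZ_Jx)$. Here $Z_J$ is complex symmetric,
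with positive definite imaginary part. The map $J\mapsto Z_J$ is injective, and the line depends
equivariantly on $J$.
\item[(W2)] Under the preimage of the unitary group of $J$, the space $L^2(\mathbb{R}^d)$ is the Fock space
of $(W_\mathbb{R},J)$, twisted by a character. The line in (W1) corresponds to the constant polynomials.
\item[(W3)] Call a function $c:\mathbb{Q}^d\rightarrow\mathbb{C}$ \textit{admissible} if it is supported on a
lattice and periodic under a lattice. For such $c$, the tempered distribution
$$
\Theta_c(\varphi)=\sum_{x\in\mathbb{Q}^d}c(x)\,\varphi(x)
$$
is fixed by a subgroup of finite index in the preimage of $\mathrm{Sp}(2d,\mathbb{Z})$.
\end{enumerate}

Admissibility is preserved by rational linear automorphisms. Every admissible function on
$\mathbb{Q}^d\times\mathbb{Q}^d$ is a finite sum of products $c(x)\,c'(y)$ of admissible functions.

\subsection{Some linear algebra}

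The first statement is Kronecker's theorem (see Chapter XV of \cite{ga}).

\begin{lem}
\label{lem:kronecker}
If the Hankel matrix $(c_{i+k})_{i,k\ge 0}$ has finite rank, then $\sum_kc_k\,z^k$ is the Taylor series of a
rational function.
\end{lem}

For the second, consider the self-adjoint operators on a real Hilbert space that differ from the identity by
a compact operator. Let $T^0$ be one of them, with kernel $E$ and exactly one negative eigenvalue. We write
operators in blocks with respect to $E\oplus E^\perp$.

\begin{lem}
\label{lem:schur}
If $T$ is sufficiently close to $T^0$ in norm, then the Schur complement
$$
\mathrm{Sc}(T)=T_{11}-T_{12}\,T_{22}^{-1}\,T_{21}\in\mathrm{End}(E)
$$
is defined and depends smoothly on $T$. If $\mathrm{Sc}(T)=0$, then $T$ has exactly one negative
eigenvalue, and $\ker T=\big\{f-T_{22}^{-1}T_{21}f\,:\,f\in E\big\}$.
\end{lem}

\begin{proof}
The block $T^0_{22}$ is invertible and has exactly one negative eigenvalue, and the same then holds for
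$T_{22}$. The invertible map $(f,v)\mapsto\big(f,v-T_{22}^{-1}T_{21}f\big)$ pulls the quadratic form of $T$
back to that of $\mathrm{Sc}(T)\oplus T_{22}$.
\end{proof}

\section{Proof of Theorem \ref{thm:surface}}

\begin{proof}
After passing to a subgroup of index at most two, we may assume $\Gamma\subseteq\mathcal{G}$. The maps $u_l$
of \S\ref{subsect:weights} are then left $\Gamma$-invariant. Suppose that $A\neq 0$ is real symmetric and
satisfies (\ref{eqn:rel-0}). We extend $A$ to a complex \textit{bilinear} form on $\mathbb{C}^m$, so that
$A(u_0,u_0)=0$.

For $j\ge 0$ and $l\in\mathbb{Z}$, set
\begin{equation}
\label{eqn:defn-p}
w_j(l)=\nu_{l-1}\,\nu_{l-2}\cdots\nu_{l-j},\qquad p_j(l)=(-1)^l\,w_j(l)\,A(u_l,u_{j-l}),
\end{equation}
with $w_0=1$. Each $p_j(l)$ is a left $\Gamma$-invariant function on $\mathcal{G}$, of weight $j$.

\begin{lem}
\label{lem:recursion}
For $j\ge 0$ and $l\in\mathbb{Z}$ we have
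\begin{eqnarray}
p_{j+1}(l+1)-p_{j+1}(l)&=&-E_+\,p_j(l),\label{eqn:raise}\\
E_-\,p_1(l)&=&\nu_{l-1}^2\,\big(p_0(l-1)-p_0(l)\big).\label{eqn:lower}
\end{eqnarray}
More generally, $E_-\,p_{j+1}(l)$ is a linear combination of $p_j(l-1)$ and $p_j(l)$.
\end{lem}

\begin{proof}
By (\ref{eqn:ladder}) and the equality $\nu_{j-l}=\nu_{l-j-1}$,
$$
E_+A(u_l,u_{j-l})=\nu_l\,A(u_{l+1},u_{j-l})+\nu_{l-j-1}\,A(u_l,u_{j+1-l}).
$$
Multiply by $(-1)^l\,w_j(l)$. Since $\nu_l\,w_j(l)=w_{j+1}(l+1)$ and $\nu_{l-j-1}\,w_j(l)=w_{j+1}(l)$, we get
(\ref{eqn:raise}). In the same way,
$$
E_-A(u_l,u_{j+1-l})=-\nu_{l-1}\,A(u_{l-1},u_{j+1-l})-\nu_{l-j-1}\,A(u_l,u_{j-l}).
$$
This proves the last assertion. For $j=0$ it gives (\ref{eqn:lower}).
\end{proof}

\begin{lem}
\label{lem:p0}
$p_0(l)=0$ for every $l\in\mathbb{Z}$.
\end{lem}

\begin{proof}
By hypothesis $p_0(0)=0$, so $p_1(1)=p_1(0)$ by (\ref{eqn:raise}). On the other hand, $A$ is symmetric and
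$\nu_0=\nu_{-1}$, so (\ref{eqn:defn-p}) gives $p_1(1)=-p_1(0)$. Hence $p_1(1)=0$.

Suppose that $p_0(l-1)=p_1(l)=0$ for some $l\ge 1$. Then $p_0(l)=0$ by (\ref{eqn:lower}), and therefore
$p_1(l+1)=0$ by (\ref{eqn:raise}). By induction, $p_0(l)=0$ for all $l\ge 0$. Finally, $p_0(-l)=p_0(l)$.
\end{proof}

The functions $p_j(l)$ cannot all vanish. If they did, we would have $A(u_l,u_{l'})=0$ whenever $l+l'\ge 0$.
Since $A$ is real, complex conjugation would extend this to all $l$ and $l'$, and Lemma \ref{lem:ladder}
would give $A=0$.

Let $r$ be the least $j$ such that $p_j(l)\neq 0$ for some $l$. By Lemma \ref{lem:p0}, $r\ge 1$. Since
$p_{r-1}$ vanishes identically, Lemma \ref{lem:recursion} shows that
$$
q=p_r(l)
$$
does not depend on $l$, and that $E_-q=0$. Thus $q\neq 0$ satisfies the hypotheses of Lemma
\ref{lem:differential}. Let $Q(z)=\sum_kc_k\,z^k$ be the corresponding holomorphic function.

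We now determine the behavior of the remaining $p_j(l)$ at large weight.

\begin{lem}
\label{lem:limit}
For fixed $i,k\ge 0$,
$$
\lim_{l\rightarrow+\infty}(-1)^l\,l^r\,A\big(u_{l+i}(e),u_{r+k-l}(e)\big)=(-1)^k\,c_{i+k}.
$$
\end{lem}

\begin{proof}
We claim that for every $s\ge 0$ the function $p_{r+s}(l)$ is a polynomial in $l$ of degree at most $s$, with
coefficients in $\mathcal{C}^\infty(\mathcal{G})$, and that the coefficient of $l^s$ is $(-E_+)^sq/s!$.
For $s=0$ this is the definition of $q$. By (\ref{eqn:raise}), the first difference in $l$ of $p_{r+s+1}(l)$
is $-E_+p_{r+s}(l)$, and the claim follows by induction.

Evaluating at $e$ and using Lemma \ref{lem:differential}, we get
$$
p_{r+s}(l)(e)=(-1)^s\,c_s\,l^s+O\left(l^{s-1}\right).
$$
Take $s=i+k$. By (\ref{eqn:defn-p}),
$$
(-1)^l\,A(u_{l+i},u_{r+k-l})=(-1)^i\,\frac{p_{r+s}(l+i)}{w_{r+s}(l+i)}.
$$
The statement follows because $w_{r+s}(l+i)\sim l^{r+s}$.
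\end{proof}

For every $l$, the matrix
$$
\Big[A\big(u_{l+i}(e),u_{r+k-l}(e)\big)\Big]_{i,k\ge 0}
$$
has rank at most $m$, because all the vectors involved lie in $\mathbb{C}^m$. So its minors of order $m+1$
vanish. By Lemma \ref{lem:limit} the same holds for $\big[(-1)^k\,c_{i+k}\big]$, and hence for the Hankel
matrix $[c_{i+k}]$. By Lemma \ref{lem:kronecker}, $Q$ is rational. This contradicts Lemma
\ref{lem:differential}.
\end{proof}

\section{Proof of Theorem \ref{thm:graph}}

\begin{proof}
Let $\lambda$ be the first positive eigenvalue of $X$, let $E$ be its eigenspace, and let $f_1,\ldots,f_m$ be
a real basis of $E$. We shall discretize a small perturbation of $-\Delta-\lambda$.

We start with the triangulations. Choose a non-zero holomorphic $1$-form $\eta$ on $X$. Then $|\eta|^2$ is a
flat metric with finitely many cone points, and it is conformal to the hyperbolic metric away from them.
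It makes $X$ a polyhedral surface. Every compact polyhedral surface has a simplicial triangulation by acute
Euclidean triangles (\cite{bz}, \cite{sa}); let $\mathcal{T}_0$ be one. Obtain $\mathcal{T}_{j+1}$ from
$\mathcal{T}_j$ by cutting each triangle into four through the midpoints of its sides. All these triangles
are acute. Let $G_j$ be the $1$-skeleton of $\mathcal{T}_j$.

Let $\mathcal{H}$ be the real Sobolev space $H^1(X)$, with inner product
$$
(u,v)_1=\int_X\big(\langle du,dv\rangle+u\,v\big)\,dV_X,
$$
where $dV_X$ is the hyperbolic area. Let $V_j$ be the space of continuous functions that are affine on each
triangle of $\mathcal{T}_j$. These functions are Lipschitz on $X$, so $V_j\subseteq V_{j+1}\subseteq\mathcal{H}$.

The union of the $V_j$ is dense in $\mathcal{H}$. Indeed, smooth functions vanishing near the cone points
are dense, since points have zero capacity in dimension two. For such a function, the piecewise affine
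interpolants converge uniformly, and so do their gradients. It follows that the orthogonal projectors
$P_j:\mathcal{H}\rightarrow V_j$ converge strongly to the identity.

For a real symmetric $m\times m$ matrix $t$, set $\kappa_t=\sum_{a,b}t_{ab}\,f_a\,f_b$ and
$$
\mathcal{Q}_t(u,v)=\int_X\langle du,dv\rangle\,dV_X-\int_X(\lambda+\kappa_t)\,u\,v\,dV_X.
$$
We only consider $t$ in a ball around $0$ so small that $\lambda+\kappa_t>0$. We can write
$\mathcal{Q}_t(u,v)=\big((I-K_t)u,v\big)_1$, where $K_t$ is compact, self-adjoint, and affine in $t$. The
operator $T^0=I-K_0$ has kernel $E$. It has exactly one negative eigenvalue, because $0$ is the only
eigenvalue of $-\Delta$ below $\lambda$, and it is simple.

By compactness, $P_jK_tP_j\rightarrow K_t$ in norm, uniformly in $t$. The operator $I-P_jK_tP_j$ is the
identity on $V_j^\perp$, and on $V_j$ it represents the restriction of $\mathcal{Q}_t$.

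\begin{lem}
\label{lem:discrete-kernel}
For all large $j$ there is a matrix $t_j$ such that the restriction of $\mathcal{Q}_{t_j}$ to $V_j$ has
exactly one negative eigenvalue and an $m$-dimensional kernel. Moreover, $t_j\rightarrow 0$, and the kernel
has a basis $f_1^j,\ldots,f_m^j$ with $f_a^j\rightarrow f_a$ in $\mathcal{H}$.
\end{lem}

\begin{proof}
For small $t$ and large $j$, define symmetric matrices
$$
F(t)_{ab}=\big(\mathrm{Sc}(I-K_t)f_a,f_b\big)_1,\qquad
F_j(t)_{ab}=\big(\mathrm{Sc}(I-P_jK_tP_j)f_a,f_b\big)_1.
$$
These are continuous in $t$, and $F_j\rightarrow F$ uniformly near $0$. The blocks $T^0_{11}$, $T^0_{12}$ and
$T^0_{21}$ vanish, so
$$
F(t)_{ab}=-\int_X\kappa_t\,f_a\,f_b\,dV_X+O\left(\|t\|^2\right).
$$
Therefore
$$
\sum_{a,b}t_{ab}\,\big(d_0F(t)\big)_{ab}=-\int_X\kappa_t^2\,dV_X.
$$
By Theorem \ref{thm:surface}, this is negative for every $t\neq 0$. Thus $d_0F$ is invertible, and $F$ has
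non-zero degree at $0$ on every sufficiently small ball. By uniform convergence, $F_j$ has a zero in any
such ball once $j$ is large. We may thus choose zeros $t_j\rightarrow 0$. Now apply Lemma \ref{lem:schur} to
the operators $I-P_jK_{t_j}P_j$, which converge to $T^0$.
\end{proof}

For each vertex $v$ of $\mathcal{T}_j$, let $\phi_v\in V_j$ be equal to $1$ at $v$ and to $0$ at the other
vertices. These functions form a basis of $V_j$. Set
$$
M_{vw}=\mathcal{Q}_{t_j}(\phi_v,\phi_w).
$$
By Lemma \ref{lem:discrete-kernel} and Sylvester's law of inertia, $M$ has corank $m$ and satisfies the
second condition in Definition \ref{defn:mu}.

Let us check the first condition. If $v\neq w$ are not adjacent, no triangle contains both, and $M_{vw}=0$.
If they are adjacent, let $\alpha$ and $\beta$ be the two angles opposite to the edge $vw$. The Dirichlet
integral is conformally invariant, so we can compute it in the flat metric. This gives
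$$
M_{vw}=-\frac12\,(\cot\alpha+\cot\beta)-\int_X(\lambda+\kappa_{t_j})\,\phi_v\,\phi_w\,dV_X<0.
$$

Finally, let $Y$ be as in the third condition. Since $Y$ is symmetric and its columns lie in $\ker M$, we have
$$
Y_{vw}=\sum_{a,b}A_{ab}\,f_a^j(v)\,f_b^j(w)
$$
for a symmetric matrix $A$. For every $x\in X$,
$$
\sum_{a,b}A_{ab}\,f_a^j(x)\,f_b^j(x)=\sum_{v,w}\phi_v(x)\,\phi_w(x)\,Y_{vw}=0,
$$
because $\phi_v(x)\,\phi_w(x)\neq 0$ only if $v$ and $w$ are equal or adjacent. Now
$f_a^j\,f_b^j\rightarrow f_a\,f_b$ in $L^1(X)$, and linear independence is an open condition. By Theorem
\ref{thm:surface}, for large $j$ the products $f_a^j\,f_b^j$, $a\le b$, are therefore linearly independent.
Hence $A=0$ and $Y=0$. We conclude that $\mu(G_j)\ge m$ for all large $j$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:conjecture}}

\begin{proof}
Apply Theorem \ref{thm:graph} to the two surfaces of \cite{fgpp}. We obtain a graph in $S_{10}$ with
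$\mu\ge 16$ and a graph in $S_{17}$ with $\mu\ge 21$. A graph that embeds in $S_\mathrm{g}$ also embeds in
$S_{\mathrm{g}+1}$. On the other hand, the right hand side of (\ref{eqn:heawood}) is at most $15$ for
$\mathrm{g}\le 15$, and at most $20$ for $\mathrm{g}\le 28$.
\end{proof}

\section{Proof of Theorem \ref{thm:theta}}

\begin{proof}
We first construct the eigenfunctions. Let $\mathbb{K}=\mathbb{Q}(\sqrt{2})$, and let $B$ be Hamilton's
quaternion algebra over $\mathbb{K}$, with basis $1,\mathbf{i},\mathbf{j},\mathbf{k}$. On the right
$B$-module $W=B^{n+1}$ consider the Hermitian form
$$
\mathsf{h}(x,y)=-\sqrt{2}\;\overline{x}_0\,y_0+\sum_{a=1}^n\overline{x}_a\,y_a.
$$
The two real embeddings of $\mathbb{K}$ give a decomposition $W\otimes_\mathbb{Q}\mathbb{R}=W_1\oplus W_2$, where
$\mathsf{h}$ has signature $(n,1)$ on $W_1$ and is positive definite on $W_2$. The corresponding isometry
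group is
$$
\mathcal{U}=\mathrm{Sp}(n,1)\times\mathrm{Sp}(n+1).
$$
We realize $\mathbf{H}^n_\mathbb{H}$ as the space of negative quaternionic lines in $W_1$.

Regard $W$ as a rational vector space, of dimension $2d=8(n+1)$. The form
$$
\omega(x,y)=\mathrm{Tr}_{\mathbb{K}/\mathbb{Q}}\,\Re\,\mathsf{h}(x\,\mathbf{i},y)
$$
is symplectic and $\mathcal{U}$-invariant. Fix a rational symplectic basis, as in \S\ref{subsect:theta}. Since
$\mathcal{U}$ is simply connected, it lifts to $\mathrm{Mp}(W_\mathbb{R})$. The group
$\Gamma_0=\mathcal{U}\cap\mathrm{Sp}(2d,\mathbb{Z})$ is arithmetic, and $\mathsf{h}$ is anisotropic over
$\mathbb{K}$. Hence $\Gamma_0$ acts properly and cocompactly on $\mathbf{H}^n_\mathbb{H}$ \cite{bh}.

For $z\in\mathbf{H}^n_\mathbb{H}$, let $J_z$ be right multiplication by $-\mathbf{i}$ on the line $z$, and by
$\mathbf{i}$ on its orthocomplement in $W_1$ and on $W_2$. This is an $\omega$-compatible complex structure,
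and $z\mapsto J_z$ is injective and equivariant.

Fix a base point $o$, with stabilizer
$$
\mathcal{K}=\mathrm{Sp}(n)\times\mathrm{Sp}(1)\times\mathrm{Sp}(n+1).
$$
Let $\varphi_o$ be a unit vector in the Gaussian line of $J_o$. The group $\mathcal{K}$ has no non-trivial
characters, so by (W2) it fixes $\varphi_o$. Thus $\varphi_{h\cdot o}=\varrho(h)\,\varphi_o$ defines a smooth
map $z\mapsto\varphi_z$ from $\mathbf{H}^n_\mathbb{H}$ to $\mathcal{S}(\mathbb{R}^d)$. By (W1),
\begin{equation}
\label{eqn:gaussian}
\varphi_z(x)=\gamma(z)\,\exp\big(\pi i\,x^tZ(z)\,x\big),
\end{equation}
where $\gamma$ is nowhere zero and $z\mapsto Z(z)$ is injective.

\begin{lem}
\label{lem:theta-eigen}
For any admissible $c$, the function $\theta_c(z)=\Theta_c(\varphi_z)$ satisfies
$\Delta\theta_c=-8n\,\theta_c$. It is invariant under a subgroup of finite index in $\Gamma_0$.
\end{lem}

\begin{proof}
The invariance follows from (W3) and the equivariance of $z\mapsto\varphi_z$.

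Each of the three factors of $\mathcal{K}$ acts transitively on the spheres of the corresponding summand of
$(W_\mathbb{R},J_o)$. Hence the only $\mathcal{K}$-invariant holomorphic polynomials are the constants. By (W2),
the $\mathcal{K}$-fixed vectors are therefore the multiples of $\varphi_o$. The Casimir operator of
$\mathrm{Sp}(n,1)$ commutes with $\mathcal{K}$, so it maps $\varphi_o$ to a multiple of itself. It follows that
$\Delta_z\varphi_z=-\lambda\,\varphi_z$ for some constant $\lambda$.

To find $\lambda$, consider the transvection of length $\tau$ along a geodesic through $o$. On
$W_\mathbb{R}$ it has the eigenvalues $e^{\tau}$ and $e^{-\tau}$, each with multiplicity four, and all its other
eigenvalues are $1$. In symplectic coordinates adapted to $J_o$, it acts on $\varphi_o$ as the unitary
dilation of four variables by the factor $e^\tau$. Hence
$$
\langle\varphi_z,\varphi_o\rangle_{L^2}=(\cosh\tau)^{-2}=1-\tau^2+O\left(\tau^4\right),
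\qquad \tau=\mathrm{dist}(o,z).
$$
The Laplacian of this function at $o$ is $-2\cdot 4n$, so that $\lambda=8n$.
\end{proof}

We now construct the relation. Let $R$ be the rational rotation of $\mathbb{R}^d\times\mathbb{R}^d$ given by
$$
R(x,y)=\left(\frac{3x+4y}{5},\frac{-4x+3y}{5}\right),
$$
and write $e^{i\alpha}=(3+4i)/5$. This number is not an algebraic integer, so $\alpha/\pi$ is irrational.
For a function $\psi$ on $\mathbb{R}^{2d}$, let $R^*\psi=\psi\circ R$. Define
$$
L=\prod_{|j|\le 2r}\left(R^*-e^{ij\alpha}\right),\qquad
\Psi_{z,w}=L\big(\varphi_z\otimes\varphi_w+\varphi_w\otimes\varphi_z\big)\in\mathcal{S}\left(\mathbb{R}^{2d}\right).
$$

\begin{lem}
\label{lem:Psi}
The map $(z,w)\mapsto\Psi_{z,w}$ vanishes on the diagonal, together with its derivatives of order at most
$r$. If $z\neq w$, then $\Psi_{z,w}\neq 0$.
\end{lem}

\begin{proof}
By (\ref{eqn:gaussian}), a derivative of $\varphi_z\otimes\varphi_w$ of order at most $r$ in $(z,w)$, evaluated
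at $w=z$, is the product of $\varphi_z\otimes\varphi_z$ with a polynomial of degree at most $2r$ in $(x,y)$. The
same is true of $\varphi_w\otimes\varphi_z$. The function $\varphi_z\otimes\varphi_z$ is $R$-invariant, because
$x^tZx+y^tZy$ is. On the polynomials of degree at most $2r$, the operator $R^*$ is diagonalizable, and its
eigenvalues are among the $e^{ij\alpha}$ with $|j|\le 2r$. Thus $L$ kills all these derivatives.

Now let $z\neq w$. Rotating the quadratic form $x^tZ(z)\,x+y^tZ(w)\,y$ through the angle $\vartheta$ gives the
form with matrix
$$
\frac{Z(z)+Z(w)}{2}\otimes\begin{pmatrix}1&0\\0&1\end{pmatrix}
+\frac{Z(z)-Z(w)}{2}\otimes
\begin{pmatrix}\cos 2\vartheta&\sin 2\vartheta\\ \sin 2\vartheta&-\cos 2\vartheta\end{pmatrix}.
$$
Since $Z(z)\neq Z(w)$, angles that are distinct modulo $\pi$ give distinct forms. Exchanging $z$ and $w$
amounts to adding $\pi/2$ to $\vartheta$.

Therefore $\Psi_{z,w}$ is a linear combination of the Gaussians attached to the angles $j\alpha$ and
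$j\alpha+\pi/2$, with $0\le j\le 4r+1$. The combination is non-trivial, since $L$ is a monic polynomial in
$R^*$. These angles are pairwise distinct modulo $\pi$. Gaussians with distinct quadratic forms are linearly
independent, as one sees by restricting them to a generic line. Hence $\Psi_{z,w}\neq 0$.
\end{proof}

Fix $z_0\neq w_0$, and choose $\xi\in\mathbb{Q}^{2d}$ with $\Psi_{z_0,w_0}(\xi)\neq 0$. Let $C$ be the
characteristic function of $\xi+N\,\mathbb{Z}^{2d}$, for a positive integer $N$, and set
$$
\kappa(z,w)=\sum_{\zeta\in\mathbb{Q}^{2d}}C(\zeta)\,\Psi_{z,w}(\zeta).
$$
As $N\rightarrow+\infty$, we have $\kappa(z_0,w_0)\rightarrow\Psi_{z_0,w_0}(\xi)$. We may thus fix $N$ so that
$\kappa\neq 0$. The function $\kappa$ is symmetric in $z$ and $w$. By Lemma \ref{lem:Psi}, it vanishes on the
diagonal together with its derivatives of order at most $r$.

Since $R$ permutes $\mathbb{Q}^{2d}$, we can transfer $L$ from the Gaussians to $C$. This replaces $C$ by a
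linear combination of the admissible functions $C\circ R^{-j}$. Writing that combination as a finite sum
$\sum_sc_s(x)\,c'_s(y)$, we obtain
$$
\kappa(z,w)=\sum_s\Big(\theta_{c_s}(z)\,\theta_{c'_s}(w)+\theta_{c_s}(w)\,\theta_{c'_s}(z)\Big).
$$
By Lemma \ref{lem:theta-eigen} and Selberg's lemma, there is a torsion-free subgroup $\Gamma$ of finite index
in $\Gamma_0$ which fixes the finitely many theta series in this sum. They descend to eigenfunctions on the
closed manifold $X=\Gamma\backslash\mathbf{H}^n_\mathbb{H}$, with eigenvalue $8n$.

Expand them in a real basis $(f_a)$ of the eigenspace. Then $\kappa(z,w)=\sum_{a,b}A'_{ab}\,f_a(z)\,f_b(w)$
for a non-zero complex symmetric matrix $A'$. At least one of $\Re A'$ and $\Im A'$ is non-zero, and we take
it as $A$.
\end{proof}

\end{document}
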